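# Best possible strong approximation of partial sums at an arbitrary rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theorems of Komlós, Major and Tusnády and their extensions give the order of the error in the Wiener approximation of partial sums when the prescribed rate is sufficiently regular. We determine the smallest possible error itself. Our results hold for every distribution on $\mathbb R^d$ with finite variance, every norm, and every nondecreasing rate $a_n$ such that $a_n/\log n\to\infty$ and $a_n/n^\gamma$ is nonincreasing for some $\gamma<1/2$.

The smallest attainable value of $\limsup\|S_n-W(n)\|/a_n$ is given by a series test. The test involves only the radius of the smallest ball containing a short piece of the walk. It yields necessary and sufficient conditions for the rates $O(a_n)$ and $o(a_n)$, and it follows from matching upper and lower bounds on the probability that an optimal coupling fails. Examples show that the classical moment criterion is not sufficient in this generality, and that the optimal error is determined neither by the largest summand nor by the largest increment.

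## 1. Introduction

Strong approximations reduce many questions about sums of independent random vectors to questions about the Wiener process; see Csörgő and Révész (1981). How much can be transferred depends on the size of the approximation error. This paper finds the smallest error that can be achieved for a given distribution at a given rate. We begin with the problem and its answer, and then turn to earlier work.

Let $S_n=X_1+\dots+X_n$ be sums of independent, identically distributed random vectors. A *coupling* is a construction of these vectors and of a Wiener process $W$ on one probability space. Given a sequence $a_n$, we ask whether some coupling satisfies $S_n-W(n)=O(a_n)$ almost surely, and how small
$$
\limsup_{n\to\infty}\|S_n-W(n)\|/a_n
$$
can be made.

There is a simple obstruction. During $o(a_n^2/\log n)$ steps the Wiener process moves by only $o(a_n)$. Up to $o(a_n)$, the error is therefore at least the radius of the smallest ball that contains the corresponding piece of the walk. We prove that, for rates between $\log n$ and $n^\gamma$ with $\gamma<1/2$, there is no other obstruction, even at the level of the constant. Nothing is assumed about the distribution beyond finite variance.

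The classical results are formulated through moments. Komlós, Major and Tusnády (1975, 1976) and Major (1976) obtained the rate $O(\log n)$ under an exponential moment and the rate $o(n^{1/p})$ under a moment of order $p>2$. More generally, for sufficiently regular $H$, the condition $EH(|X_1|)<\infty$ gives the rate $O(H^{-1}(n))$. The necessity of such conditions goes back to Breiman (1967), who considered single large summands. The use of short increments as an obstruction goes back to Bártfai (1966) and Erdős and Rényi (1970).

Sakhanenko (1984, 2006) and Shao (1995) treated non-identically distributed summands and made the dependence on the distributions explicit. Einmahl (1989) and Zaitsev (1998) obtained multivariate versions; see the survey of Zaitsev (2002). More recently, Waudby-Smith, Larsson and Ramdas (2025) characterized the classes of distributions over which the two classical rates hold uniformly, and Ye and Austern (2025) gave computable bounds.

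Where these results are sharp, they are sharp in order, either over a class of distributions or for a regular rate. We are not aware of a published criterion for general rates, or of a determination of the best constant in the range considered here. We give both. The two boundary regimes, $a_n\asymp\log n$ and $a_n=n^{1/2-o(1)}$, are not covered.

The main difficulty is to separate the constant from the losses in the known inequalities. We use those inequalities only for the small summands, where they produce a negligible error. The path of the remaining summands is replaced by a polygon through the centres of its enclosing balls, and this step accounts for the whole error. The polygon is then absorbed into the Gaussian part of the walk. This is possible because its large displacements remain unlikely even after the noisy path has been observed.

Section 2 contains the finite sample bounds, and Section 3 the almost sure result. Two examples are worked out in Section 4. The proofs are in Appendices A and B.

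## 2. Two-sided bounds for the optimal coupling

Throughout, $\|\cdot\|$ is a fixed norm on $\mathbb R^d$, $|\cdot|$ is the Euclidean norm, $W$ is a standard Wiener process in $\mathbb R^d$, and $S_0=0$.

**Assumption 2.1.** $X,X_1,X_2,\dots$ are independent and identically distributed, with mean zero and identity covariance matrix.

Since the norm is arbitrary, any nonsingular covariance matrix can be reduced to the identity. Define
$$
\Delta_n=\max_{k\le n}\|S_k-W(k)\|,\qquad \pi_n(x)=\inf P(\Delta_n>x),
$$
where the infimum is over all couplings. For a finite set $F\subset\mathbb R^d$ let $\operatorname{rad}F=\min_c\max_{v\in F}\|v-c\|$ be its Chebyshev radius, and put
$$
R_\ell=\operatorname{rad}\{S_0,\dots,S_\ell\},\qquad S^*_\ell=\max_{k\le\ell}\|S_k\|.
$$
If $d=1$, then $R_\ell$ is half the range of the walk.

We consider levels $x=x_n$ and integer window lengths $\ell=\ell_n$. Here $n$ may tend to infinity along a subsequence.

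**Assumption 2.2.** $x/\log n\to\infty$, $x\le n^\gamma$ for some $\gamma<1/2$, and $\ell\asymp x^2/\log n$.

**Assumption 2.3.** $nE[\|X\|^2;\|X\|>2x]=O(x^2)$.

Assumption 2.3 limits the variance carried by values that are too large to be observed in a successful coupling. It will be verified, not assumed, in the proof of the almost sure result. Set
$$
q_n=\frac n\ell P(R_\ell>x)+P(S_\ell^*>x).
$$
The first term is essentially the expected number of disjoint windows in which the walk does not fit into a ball of radius $x$. The second term is present because the first ball must be centred at $W(0)=0$.

**Theorem 2.1.** *Suppose that Assumptions 2.1 and 2.2 hold, and let $0<\varepsilon<1$, $A>0$.*

*(i) If Assumption 2.3 holds, there is a constant $C$ such that, for all large $n$,*
$$
\pi_n((1+\varepsilon)x)\le Cq_n+n^{-A}.
$$

*(ii) There is $\delta>0$, depending only on $\varepsilon$, $A$, $d$ and the norm, such that if $\ell\le\delta x^2/\log n$, then for all large $n$*
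$$
\pi_n((1-\varepsilon)x)+n^{-A}\ge\max\left\{1-e^{-\lfloor n/\ell\rfloor P(R_\ell>x)},\,P(S^*_\ell>x)\right\}\ge\tfrac18\min(1,q_n).
$$

Thus the level is identified up to a factor $1\pm\varepsilon$, and the probability up to a constant factor and a polynomially small remainder of any order. Part (ii) is elementary. The substance of the theorem is part (i), in which no distribution-dependent constant multiplies $x$.

## 3. The almost sure invariance principle

We now fix a rate.

**Assumption 3.1.** $a_n>0$ is nondecreasing, $a_n/\log n\to\infty$, and $a_n/n^\gamma$ is nonincreasing for some $0<\gamma<1/2$.

The sequence may alternate in any way between flat stretches and stretches of growth, so it can be adapted to an irregular distribution. For $c,\delta>0$ let
$$
\ell_n(\delta)=\left\lceil\frac{\delta a_n^2}{\log n}\right\rceil,\qquad
\mathcal I(c,\delta)=\sum_{n\ge2}\frac{P(R_{\ell_n(\delta)}>ca_n)}{\ell_n(\delta)},
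$$
and define
$$
\kappa=\inf\{c>0:\ \mathcal I(c,\delta)<\infty\text{ for some }\delta>0\},\qquad\inf\emptyset=\infty .
$$

**Theorem 3.1.** *If Assumptions 2.1 and 3.1 hold, then every coupling satisfies*
$$
\limsup_{n\to\infty}\frac{\|S_n-W(n)\|}{a_n}\ge\kappa\quad a.s.,\tag{3.1}
$$
*and there is a coupling for which equality holds. Moreover,*
$$
\kappa=\lim_{\delta\downarrow0}\limsup_{n\to\infty}\frac{\operatorname{rad}\{S_n,\dots,S_{n+\ell_n(\delta)}\}}{a_n}\quad a.s.\tag{3.2}
$$

Relation (3.2) says that the optimal error can be read off from the walk alone. The following consequence is immediate.

**Corollary 3.1.** *Under the assumptions of Theorem 3.1, the rate $O(a_n)$ is attainable if and only if $\mathcal I(c,\delta)<\infty$ for some $c$ and $\delta$. The rate $o(a_n)$ is attainable if and only if for every $c$ there is $\delta$ with $\mathcal I(c,\delta)<\infty$.*

## 4. Two examples

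Let $t_1=2$, $n_j=t_j^{4j^2+1}$ and $t_{j+1}=n_j^4$. The first example shows that the optimal error can be the solution of a knapsack problem with a geometric objective.

**Example 4.1.** Fix distinct nonzero vectors $v_1,\dots,v_m$ with costs $c_1,\dots,c_m>0$. For all large $j$ let $P(X=t_jv_i)=bt_j^{-2-c_i}$. Take $b$ small, and place the remaining mass on a bounded set so that Assumption 2.1 holds.

A word in the $v_i$ has a total cost and defines a path of partial sums. Let $B>\min c_i$ not be the cost of any word, and let $r$ be the largest radius of a path of cost less than $B$. Then, with $t=t_j$ and $n=\lceil t^{2+B}\rceil$,
$$
\pi_n(yt)\to0\quad\text{if }y>r,\qquad\pi_n(yt)\to1\quad\text{if }0<y<r .
$$

To see this, take $x=yt$ and $\ell\sim\delta x^2/\log n$ with $\delta$ small, so that $n/\ell=t^{B+o(1)}$. The steps of the form $tv_i$ in a window spell a given word of cost $c$ with probability $t^{-c+o(1)}$. If $y<r$, Lemma A.1 below gives $(n/\ell)P(R_\ell>x)\to\infty$, and Theorem 2.1(ii) applies.

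If $y>r$, Assumption 2.3 holds, because $\|v_i\|\le2r$ whenever $c_i<B$. The event $R_\ell>x$ then requires one of the following:

- a word of cost greater than $B$;
- a step $t_{j'}v_i$ with $j'>j$;
- a partial sum of the smaller steps exceeding $(y-r)t$ in norm.

Each has probability $o(\ell/n)$, the last by Bernstein's maximal inequality. Also $P(S_\ell^*>x)\to0$ by Kolmogorov's inequality. Hence $q_n\to0$, and Theorem 2.1(i) applies.

For $d=1$ and the single letter $v_1=1$ of cost 1, we get $r=\lfloor B\rfloor/2$, whereas the largest summand is $t$.

In the Euclidean plane, take $|v_1|=|v_1+v_2|=1$, $|v_2|=1/2$, $c_1=3$, $c_2=2$ and $B=11/2$. Every admissible path has diameter at most 1. However, the word $v_1v_2$ traces an acute triangle, and $r=2/\sqrt{15}>1/2$. So the radius cannot be replaced by half of the largest increment.

The second example shows that the moment criterion does not extend to general rates.

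**Example 4.2.** Let $d=1$ and $P(X=\pm t_j)=bt_j^{-3}$. Put the remaining mass at zero, and choose $b$ so that $EX^2=1$. Set $a_n=t_1$ for $n\le n_1$, and
$$
a_n=\min\{jt_j(n/n_j)^{2/5},\,(j+1)t_{j+1}\},\qquad n_j<n\le n_{j+1}.
$$
Assumption 3.1 holds. For large $j$ we have $a_n=jt_j$ when $j^{5/2}t_j^{11/4}\le n\le n_j$. Consequently $\sum_nP(|X|>\varepsilon a_n)<\infty$ for every $\varepsilon>0$, that is, $X_n=o(a_n)$ a.s.

On the other hand, $j^2$ given steps all equal $t_j$ with probability at least $t_j^{-4j^2}$. By the Borel–Cantelli lemma, a run of this kind occurs in $(n_j/2,n_j]$ for all large $j$. Its radius is $ja_{n_j}/2$. By (3.2), $\kappa=\infty$, so even the rate $O(a_n)$ is unattainable.

## Appendix A. Proof of Theorem 2.1

Write $N=\log n$, $\tau=x/N\to\infty$ and $\beta=1-2\gamma$, so that $\ell\asymp\tau^2N$. Constants $C$ do not depend on $n$, and all statements are meant for large $n$.

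For a finite list of vectors, $\Psi$ denotes either the radius or the largest norm of the path of its partial sums, started at zero. Deleting an entry changes $\Psi$ by at most the norm of that entry. Let $\Psi_k(B)$ be $\Psi$ evaluated at the list of those $X_1,\dots,X_k$ which lie in $B$. Thus $\Psi_\ell:=\Psi_\ell(\mathbb R^d)$ is $R_\ell$ or $S^*_\ell$.

We start with three lemmas on the large summands.

**Lemma A.1.** *Let $t=t_n\to\infty$ satisfy $\tau E[\|X\|;\|X\|>t]\to0$, and fix $\varepsilon>0$. Then, for all $y$ and all Borel sets $B\subset\{\|v\|>t\}$,*
$$
P(\Psi_\ell(B)>y+\varepsilon x)\le2P(\Psi_\ell>y).
$$

*Proof.* Condition on the positions and values of the steps in $B$. The other steps are independent, with bounded second moments and with means $o(1/\tau)$. Since $\ell/\tau=O(x)$ and $\ell=o(x^2)$, Kolmogorov's inequality shows that their partial sums stay within $\varepsilon x$ of zero with probability at least $1/2$. ∎

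Part (i) of the theorem is trivial when $q_n>1$. In the rest of its proof we may therefore suppose that Assumptions 2.1–2.3 hold together with
$$
P(R_\ell>x)\le n^{-\beta}.\tag{A.1}
$$

**Lemma A.2.** *With $c=\beta/80$,*
$$
w:=E\big[\|X\|^2e^{c\|X\|/\tau};\ \sqrt\tau<\|X\|\le2x\big]\to0 .
$$

*Proof.* Choose finitely many linear functionals $f$ of norm one such that $\max_ff(v)\ge\|v\|/2$ for all $v$. Fix one of them and $y\in[\tau,2x]$. Let
$$
B=\{f>y/2\},\qquad j=\lceil8x/y\rceil\le10x/y,\qquad b=\lfloor\ell/j\rfloor\asymp\tau y .
$$
If each of $j$ disjoint groups of $b$ steps contains a step in $B$, then the steps in $B$ form a path of radius greater than $2x$. Lemma A.1 and (A.1) give
$$
\big(1-e^{-bP(X\in B)}\big)^j\le2n^{-\beta}\le n^{-\beta/2}.
$$
By Chebyshev's inequality $bP(X\in B)\le C$. Hence, after summing over $f$,
$$
P(\|X\|>y)\le C(\tau y)^{-1}e^{-4cy/\tau},\qquad\tau\le y\le2x .
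$$
For $D\ge1$, the contribution of $\|X\|>D\tau$ to $w$ is thus at most $C\sum_{i\ge0}2^iD\exp(-2c2^iD)$, which is small when $D$ is large. The remaining contribution is at most $e^{cD}E[\|X\|^2;\|X\|>\sqrt\tau]\to0$. ∎

Fix $\varepsilon$ and $A$. By Assumption 2.3 we can choose $M_0\ge2$ such that
$$
nE[\|X\|;\|X\|>M_0x]\le\varepsilon x.\tag{A.2}
$$
Put
$$
\theta=\tau\max\{w^{1/4},\tau^{-1/2},N^{-1}\}=o(\tau),\qquad c_1=\min\{c,\beta/(2M_0)\}.
$$
We call a step a *jump* if it lies in $J=\{\theta<\|v\|\le M_0x\}$, and we write $p=P(X\in J)$.

By Lemma A.2 and Assumption 2.3, both $E[\|X\|^2e^{c_1\|X\|/\tau};X\in J]$ and $E[\|X\|^2;\|X\|>\theta]$ are at most $w+O(n^{-\beta/2})=o(\theta^2/\tau^2)$. Therefore
$$
p\le E[e^{c_1\|X\|/\tau};X\in J]=o(\tau^{-2}),\qquad E[\|X\|;\|X\|>\theta]=o(1/\tau).\tag{A.3}
$$
If $L'=O(\tau^2N)$ and $y>0$ is fixed, the exponential Markov inequality now gives
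$$
P\Big(\sum_{i\le L'}\|X_i\|1\{X_i\in J\}>yx\Big)\le n^{-c_1y+o(1)}.\tag{A.4}
$$

The next lemma compresses the jumps of a long window into a short one.

**Lemma A.3.** *If $L'=O(\tau^2N)$, then*
$$
P(\Psi_{L'}(J)>(1+3\varepsilon)x)\le CP(\Psi_\ell>x)+n^{-A}.
$$

*Proof.* For $j\le\ell/2$ we have $\binom{L'}j\le C^j\binom\ell j$. Call a jump big if its norm exceeds $\varepsilon x/2$, and small otherwise.

By (A.4), there is a constant $j_1$ which bounds the number of big jumps outside an event of probability $n^{-A-1}$. Since $u:=\max(L'p,1)/N\to0$, the bound $P(\mathrm{Bin}(L',p)\ge j)\le(eL'p/j)^j$ shows that the total number of jumps is at most $j_0=N/\sqrt{\log(1/u)}=o(N)$ outside another such event. We discard both events.

Suppose first that the norms of the small jumps add up to at most $\varepsilon x$. Then the big jumps alone have $\Psi>(1+2\varepsilon)x$. Let $p'$ be the probability of a big jump, and let $Q'_j$ be the probability that $j$ independent big jumps have $\Psi>(1+2\varepsilon)x$. As $\ell p'\to0$, this case has probability at most
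$$
\sum_{j\le j_1}\binom{L'}jp'^jQ_j'\le C\sum_{j\le j_1}\binom\ell jp'^j(1-p')^{\ell-j}Q'_j\le CP(\Psi_\ell>x).
$$
The last inequality is Lemma A.1.

In the opposite case we can delete small jumps of total norm in $(\varepsilon x/2,\varepsilon x]$, and the retained jumps have $\Psi>(1+2\varepsilon)x$. Let $P_i$ be the probability that $i$ independent jumps have total norm greater than $\varepsilon x/2$. Let $Q_j$ be the probability that $j$ independent jumps have $\Psi>(1+2\varepsilon)x$. A union bound over the disjoint sets of deleted and retained indices bounds the probability of this case by
$$
\Big(\sum_i\binom{L'}ip^iP_i\Big)\Big(\sum_{j\le j_0}\binom{L'}jp^jQ_j\Big).
$$
By the exponential Markov inequality and (A.3), the first factor is at most
$$
n^{-c_1\varepsilon/2}(1+o(\tau^{-2}))^{L'}=n^{-c_1\varepsilon/2+o(1)}.
$$
By Lemma A.1, the second is at most $2C^{j_0}(1-p)^{-\ell}P(\Psi_\ell>x)=n^{o(1)}P(\Psi_\ell>x)$. ∎

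We next approximate sums over long blocks. We use the dyadic scheme of Komlós, Major and Tusnády with the transform of Rosenblatt (1952), as in Einmahl (1989) and Zaitsev (1998). The gain for nearly Gaussian summands is of the kind studied by Götze and Zaitsev (2001). We prove the version that we need.

A random vector $\xi$ in $\mathbb R^k$, whose law depends on $n$, satisfies *condition (C)* with parameters $\rho\in(0,1]$ and $1/n\le\eta\to0$ if the following hold.

- $\xi$ has mean zero and identity covariance matrix.
- $\Lambda(z)=\log Ee^{\langle z,\xi\rangle}$ is analytic on the complex ball $|z|\le\rho$, and its third partial derivatives are bounded there by $\eta/\rho$.
- For real $h,t$ with $|h|\le\rho/2$,
$$
|Ee^{\langle h+it,\xi\rangle}|\le\exp\{\Lambda(h)-\min(|t|^2,1)/20-|t|^2/n^5\}.
$$

The condition passes to subvectors. If $\xi'$ is an independent copy of $\xi$, it also passes to $(\xi+\xi',\xi-\xi')/\sqrt2$, with $\eta$ multiplied by a constant.

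Let $Y$ be the sum of $T$ independent copies of $\xi$, divided by $\sqrt T$. It has a density. Let $F_i$ be the conditional distribution function of $Y_i$ given $Y_1,\dots,Y_{i-1}$, and set $Z_i=\Phi^{-1}(F_i(Y_i))$, where $\Phi$ is the standard normal distribution function. Then $Z$ is standard normal, and $(Z_i,\dots,Z_k)$ is independent of $(Y_1,\dots,Y_{i-1})$.

**Lemma A.4.** *There is $K_0=K_0(A,k)$ such that, if (C) holds and $K_0N/\rho^2\le T\le2n$, then with probability at least $1-n^{-A}$*
$$
|Z-Y|\le Ce_T(1+|Y|^2),\qquad e_T=\eta/(\rho\sqrt T).
$$

*Proof.* Since $\Lambda(h)\le0.6|h|^2$ for real $|h|\le\rho/2$, we have
$$
P(|Y_i|>u)\le2e^{-u^2/3},\qquad 0\le u\le\rho\sqrt T/2.\tag{A.5}
$$
Choose $z=C\sqrt N$ with $z^2\ge9N$ and $2ke^{-z^2/(3k)}\le n^{-A-1}$. Take $K_0$ so large that $12z\le\rho\sqrt T/4$. Then $P(|Y|>z)\le n^{-A-1}$. Note that $e_Tz\to0$ and $e_T\ge n^{-2}$.

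Let $f_i$ be the density of $(Y_1,\dots,Y_i)$, and let $\Lambda_i$ be the restriction of $\Lambda$ to the first $i$ coordinates. For $|y|\le12z$ there is a unique $h$ with $|h|\le\rho/2$ and $\sqrt T\nabla\Lambda_i(h)=y$, because $\nabla\Lambda_i$ minus the identity has Lipschitz constant $O(\eta)$. It satisfies $|h|\le2|y|/\sqrt T$. The function $G_i(y)=\sqrt T\langle h,y\rangle-T\Lambda_i(h)$ has gradient $\sqrt Th$ and Hessian $I+O(e_T|y|)$.

Fourier inversion gives
$$
f_i(y)=\frac{e^{-G_i(y)}}{(2\pi)^i}\int\exp\big\{T[\Lambda_i(h+\mathrm it/\sqrt T)-\Lambda_i(h)]-\mathrm i\langle t,y\rangle\big\}dt,
$$
where for large $t$ the integrand is understood as the corresponding power of the tilted characteristic function. For $|t|\le\rho\sqrt T/2$ the exponent is $-|t|^2/2+O(e_T(|y||t|^2+|t|^3))$. By (C), the rest of the integral is at most $Cn^{5k/2}e^{-\rho^2T/80}$, which is below $n^{-2}$ if $K_0$ is large. Thus
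$$
f_i(y)=(2\pi)^{-i/2}\exp\{-G_i(y)+O(e_T(1+|y|))\}.\tag{A.6}
$$

Fix $y'\in\mathbb R^{i-1}$ with $|y'|\le z$, and let $h'$ correspond to $y'$. Put $m=\sqrt T\,\partial_i\Lambda_i(h',0)=O(e_T|y'|^2)$. Then $G_i(y',m)=G_{i-1}(y')$ and $\partial_iG_i(y',m)=0$. By (A.6) and Taylor's formula, the conditional density $g$ of $Y_i-m$ given $y'$ satisfies
$$
\left|\log\frac{g(u)}{\Phi'(u)}\right|\le\psi(u):=Ce_T(b+|u|)(1+u^2),\qquad|u|\le10z,
$$
where $b=1+|y'|$.

Write $\bar\Phi=1-\Phi$. By (A.5) and Markov's inequality, the mass of $g$ outside $[-10z,10z]$ is at most $e^{-4z^2}\le e_T\bar\Phi(2z)$, except for a set of $y'$ of probability at most $2e^{-4z^2}$. We discard these sets.

Let $0\le y\le2z$ and $0\le v\le10z-y$. Then
$$
\psi(y+v)-\psi(y)\le Ce_T(b+y+v)(1+y+v)v\le(1+y+v)v/10,
$$
and $\Phi'(y+v)\le(1+y)e^{-yv-v^2/2}\bar\Phi(y)$. Integrating in $v$, and using $|e^{\pm s}-1|\le se^s$ for $s\ge0$, we obtain
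$$
\int_y^{10z}\Phi'(u)e^{\pm\psi(u)}du=\bar\Phi(y)e^{\pm\psi(y)}\{1+O(e_T(b+y))\}.
$$
Hence $\log(\int_y^\infty g/\bar\Phi(y))=O(\psi(y))$.

The normal hazard rate is at least a constant times $1+y$ on $[y-(1+y)/2,\infty)$. It follows that
$$
\Big|\Phi^{-1}\Big(\int_{-\infty}^yg\Big)-y\Big|\le Ce_T(b+y)(1+y).
$$
The same argument applies to negative $y$. On $\{|Y|\le z\}$ we take $y=Y_i-m$, which completes the proof. ∎

**Lemma A.5.** *Let $\xi\in\mathbb R^d$ satisfy (C), and let $U(k)$ be the partial sums of independent copies of $\xi$. There is $K_1=K_1(A,d)$ such that, if $\rho^2L\ge K_1N$ and $2^rL\le2n$, then for some coupling*
$$
P\Big(\max_{i\le2^r}|U(iL)-W(iL)|>C\eta N/\rho\Big)\le n^{-A}.
$$

*Proof.* Split $(0,2^rL]$ dyadically, down to intervals of length $L$. Let $\tilde U_I$ be the sum over $I$ divided by $|I|^{1/2}$. For an interval $I$ with halves $I'$ and $I''$, apply Lemma A.4, with $A+2$ in place of $A$, to
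$$
Y_I=(\tilde U_{I'}+\tilde U_{I''},\ \tilde U_{I'}-\tilde U_{I''})/\sqrt2 .
$$
Let $Z_I$ consist of the last $d$ coordinates of its transform. Transform the normalized total sum in the same way.

Given all sums at one level, the splittings of the intervals at that level are independent, and each depends only on its own sum. The resulting vectors are therefore independent and standard normal. Lévy's midpoint construction turns them into the values $W(iL)$.

If $|I|=2T$, the midpoint displacements of $U$ and $W$ on $I$ differ by at most $C(\eta/\rho)(1+|Y_I|^2)$. The error at a grid point is bounded by the sum of these quantities along one branch of the tree, plus the analogous term for the total sum.

Let $\tilde U_0,\dots,\tilde U_r$ be the normalized sums over the leaf of the branch and over the successive siblings of the intervals on it. They are independent. The normalized sums along the branch are combinations of them with geometrically decreasing coefficients. By Young's convolution inequality, the error is at most
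$$
C(\eta/\rho)\Big(N+\sum_{j\le r}|\tilde U_j|^2\Big).
$$
With $z$ as in the preceding proof, all $|\tilde U_I|$ are at most $z$ outside an event of probability $O(n^{-A-1})$. By (A.5), $E\exp\{\min(|\tilde U_j|^2,z^2)/(6d)\}\le C$. Since $r+1\le2N$, the exponential Markov inequality and a union bound over the branches show that all these sums are $O(N)$ with the required probability. ∎

The following lemma plays the central role. It absorbs rare local displacements into Gaussian noise. Transport along a conditional expectation velocity field is a familiar device; see Otto and Villani (2000) and Bonis (2020). Here we use the fact that the field is much smaller than the displacement which it replaces.

**Lemma A.6.** *Let $m\le2n$, and let $\omega_1,\dots,\omega_{m+1}$ be independent. Let $V_i=V_i(\omega_i)$ and $H_i=H_i(\omega_i,\omega_{i+1})$ be vectors in $\mathbb R^d$ such that, for some constants $M,\alpha>0$,*
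$$
\|V_i\|,\|H_i\|\le Mx,\qquad P(\|H_i\|>\varepsilon x)\le n^{-\alpha}.
$$
*Let the $g_i$ be independent centred normal vectors, independent of the $\omega_i$, with covariance matrices at least $(L/2)I$. Put*
$$
Z^{(t)}_i=\sum_{j\le i}(g_j+V_j)+tH_i,\qquad i\le m.
$$
*There is $K_2$, depending only on $M$, $\alpha$, $A$, $d$ and the norm, such that if $L\ge K_2x^2/N$, then the laws of $Z^{(0)}$ and $Z^{(1)}$ have a coupling in which $\max_i\|Z_i^{(1)}-Z_i^{(0)}\|\le3\varepsilon x$ with probability at least $1-n^{-A}$.*

*Proof.* The vector $Z^{(t)}$ is a nondegenerate normal vector plus an independent bounded vector. Hence $v_t(z)=E[H\mid Z^{(t)}=z]$ is bounded, jointly continuous, and Lipschitz in $z$ uniformly in $t\in[0,1]$.

For test functions $f$ we have $\frac d{dt}Ef(Z^{(t)})=E\langle\nabla f,v_t\rangle(Z^{(t)})$. The laws of $Z^{(t)}$ thus solve the continuity equation with velocity $v_t$. For a bounded Lipschitz field, the solution is the image of the initial law under the flow of $\dot z=v_t(z)$ (Ambrosio, Gigli and Savaré, 2008, Proposition 8.1.8). For the coupling defined by this flow, Jensen's inequality gives
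$$
E\big(\|Z_i^{(1)}-Z_i^{(0)}\|-2\varepsilon x\big)_+\le\int_0^1E\big(E[\|H_i\|\mid Z^{(t)}]-2\varepsilon x\big)_+dt.\tag{A.7}
$$

Fix $i$ and $t$. The integrand can only increase if we also condition on all $\omega_j$ with $j\ne i,i+1$, so we treat these as fixed. The pair $\omega=(\omega_i,\omega_{i+1})$ affects at most four increments of $Z^{(t)}$. The conditional laws $P_\omega$ of $Z^{(t)}$ are therefore normal with a common covariance, and the Mahalanobis distance between any two of their means is at most
$$
D=CMx/\sqrt L\le CM\sqrt{N/K_2}.
$$
Put $u=\sqrt{2(A+2)N}$. The logarithm of the likelihood ratio is normal, so for every Borel set $B$ and all $\omega,\omega'$,
$$
P_\omega(B)\le e^{D^2/2+Du}P_{\omega'}(B)+e^{-u^2/2}\le n^{\alpha/2}P_{\omega'}(B)+n^{-A-2},
$$
provided $K_2$ is large.

Let $\mathcal E=\{\|H_i\|>\varepsilon x\}$, an event determined by $\omega$, and let $B=\{z:P(\mathcal E\mid Z^{(t)}=z)>\varepsilon/M\}$. Averaging the last inequality over $\omega'$, and over $\omega\in\mathcal E$, we get
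$$
\frac\varepsilon MP(Z^{(t)}\in B)\le P(\mathcal E,\,Z^{(t)}\in B)\le n^{-\alpha}\big\{n^{\alpha/2}P(Z^{(t)}\in B)+n^{-A-2}\big\}.
$$
Hence $P(Z^{(t)}\in B)\le n^{-A-2}$. Outside $B$ the conditional mean of $\|H_i\|$ is at most $2\varepsilon x$. So (A.7) is at most $Mxn^{-A-2}$. Markov's inequality and summation over $i$ finish the proof. ∎

We can now construct the coupling. Let $L=\lceil Kx^2/N\rceil$, and call $((i-1)L,iL]$ the $i$th block. For $i\ge1$, let $D_i$ be the radius of the path of the jumps in blocks $i$ and $i+1$. Let $D_0$ be the largest norm of the path of the jumps in the first block.

**Lemma A.7.** *If $K$ is a sufficiently large constant, there is a coupling with the following property. Outside an event of probability $O(n^{-A})$, if $\max_{k\le n}\|X_k\|\le2x$, then*
$$
\|S_k-W(k)\|\le\max(D_{i-1},D_i)+5\varepsilon x
$$
*for every $i$ and every $k\le n$ in the $i$th block.*

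*Proof.* Choose $m=2^r$ with $n\le mL<2n$. We work with $m+1$ blocks. Steps of norm greater than $M_0x$ are replaced by zero. Successive couplings are joined by means of regular conditional distributions. "With high probability" means outside an event of probability $O(n^{-A})$.

*Step 1: the small steps.* Given that it is not a jump, a step is bounded by $\theta$. Its mean $\mu$ is $o(1/\tau)$ by (A.3), and its covariance $\Sigma_0$ tends to $I$.

We use the following result of Zaitsev (1998); see Corollary 1 and Section 3 of Zaitsev (2002). Suppose $k\ge3$ independent copies of a centred vector in $\mathbb R^d$ have identity covariance and Euclidean norm at most $b\ge1$. Then they can be coupled with standard normal vectors so that the largest distance between the partial sums exceeds $C_db(\log k+u)$ with probability at most $e^{-u}$, for all $u\ge0$.

Applying this to the successive non-jump steps, we replace them by independent $N(\mu,\Sigma_0)$ vectors, independent of the positions and values of the jumps. With high probability the error is $O(\theta N)=o(x)$. We also add an independent $N(0,n^{-4}I)$ vector to each jump, at negligible cost.

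The new steps $\tilde X_k$ are independent and identically distributed. By (A.2) and Assumption 2.3, their mean $\tilde\mu$ and covariance $\tilde\Sigma$ satisfy
$$
n\|\tilde\mu\|\le\varepsilon x,\qquad\tilde\Sigma=I+O(x^2/n).\tag{A.8}
$$

By (A.3), there is $c_2>0$, not depending on $K$, such that uniformly for complex $|z|\le c_2/\tau$
$$
Ee^{\langle z,\tilde X\rangle}=e^{\langle z,\mu\rangle+\langle z,\Sigma_0z\rangle/2}\{1+o(\tau^{-2})\}.
$$
By Cauchy's estimates, the third derivatives of the logarithm are $o(\tau)$ on the ball of half this radius. For real $h$ in that ball, a jump has probability at most $1/2$ under the exponentially tilted law. The tilted characteristic function is therefore bounded in modulus by
$$
e^{-|t|^2/(2n^4)}\big(1+e^{-|t|^2/4}\big)/2 .
$$
Thus $\tilde\Sigma^{-1/2}(\tilde X-\tilde\mu)$ satisfies (C) with $\rho=c_2/(4\tau)$ and some $\eta\to0$.

*Step 2: extracting an independent Wiener process.* In block $i$, represent the centred normal steps as the successive unit increments of a Wiener process $B_i$ with covariance $\Sigma_0$, independent of the jumps. Let $\nu_i$ be the number of jumps in the block. Put $s=1-1/\tau$ and
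$$
\zeta_i=B_i(\max(L-\nu_i,sL))-B_i(sL).
$$
Let $\omega_i$ consist of $\zeta_i$ and the positions and values of the jumps in the block. Concatenating the paths $B_i(su)$, $0\le u\le L$, gives a Wiener process $B$ with covariance $s\Sigma_0$, independent of all the $\omega_i$.

Let $\Pi$ be the path whose $k$th step is $\tilde X_k$ at a jump and $\mu$ otherwise, with $\zeta_i$ added at the last step of block $i$.

Since $p=o(\tau^{-2})$, we have $P(\nu_i>L/\tau)\le e^{-L/\tau}\le n^{-K\tau}$. If all $\nu_i\le L/\tau$, then $B+\Pi$ equals the walk of the $\tilde X_k$ at the block ends. Inside a block the two differ by an increment of $B_i$ over a time of at most $L/\tau$. With high probability these increments are all $O(\sqrt{LN/\tau})=o(x)$.

We have $L\|\mu\|=o(x)$. Given the jumps, $\zeta_i$ is normal with covariance at most $(L/\tau)\Sigma_0$. So with high probability, over any two consecutive blocks, the increments of $\Pi$ agree with those of the path of the jumps up to $o(x)$.

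Let $\sigma_i$ be the sum of the norms of the steps of $\Pi$ in block $i$. The same bounds and (A.4) give, for each fixed $y>0$,
$$
P(\sigma_i>yx)\le n^{-c_1y/2}.\tag{A.9}
$$
Put $M_1=2(A+3)/c_1$, and set all steps of $\Pi$ to zero in the blocks with $\sigma_i>M_1x$. With high probability this changes nothing.

*Step 3: the polygon of centres.* For $i\ge1$, let $\Pi(iL)+H_i$ be the centre of a smallest ball containing
$$
\{\Pi(k):(i-1)L\le k\le(i+1)L\}.
$$
We choose $H_i$ as a measurable function of $(\omega_i,\omega_{i+1})$, and set $H_0=0$. Let $G$ interpolate the points $\Pi(iL)+H_i$ linearly.

For $k$ in block $i$, the point $G(k)$ is a convex combination of the two adjacent centres. Hence, with high probability,
$$
\|\Pi(k)-G(k)\|\le\max(D_{i-1},D_i)+o(x).\tag{A.10}
$$

*Step 4: absorbing the centres.* Let $g_i$ and $V_i$ be the block increments of $B$ and $\Pi$. In the notation of Lemma A.6, $B+G$ is the linear interpolation of $Z^{(1)}$ plus the process $B^\circ$ formed by the bridges of $B$ over the blocks. The process $B^\circ$ is independent of $Z^{(1)}$, and we keep it independent of everything constructed below.

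Since $\|H_i\|\le\sigma_i+\sigma_{i+1}$, the truncation in Step 2 and (A.9) show that Lemma A.6 applies with $M=2M_1$ and $\alpha=c_1\varepsilon/5$. These constants do not depend on $K$. For large $K$ we can therefore replace $Z^{(1)}$ by $Z^{(0)}$, with error at most $3\varepsilon x$ with high probability.

*Step 5: the block sums.* By Step 2, the law of $Z^{(0)}$ is within $O(n^{-A})$ in total variation of the law of the walk of the $\tilde X_k$ at the block ends. Since $\rho^2L\ge c_2^2KN/16$, Lemma A.5 applies for large $K$. It replaces these values by $iL\tilde\mu+\tilde\Sigma^{1/2}W(iL)$, with error $O(\eta\tau N)=o(x)$.

Complete $W$ by using $(s\Sigma_0)^{-1/2}B^\circ$ as its bridges. By (A.8), with high probability the path now obtained differs from $W$ on $[0,n]$ by at most
$$
\varepsilon x+O\big((x^2/n)\sqrt{nN}\big)+o(\sqrt{LN})=\varepsilon x+o(x).
$$
Adding the errors of the five steps proves the lemma. ∎

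**Proof of Theorem 2.1.** (i) A step of norm greater than $2x$ forces $R_\ell>x$. Also $\ell P(\|X\|>2x)\le1$ by Chebyshev's inequality. Hence
$$
\ell P(\|X\|>2x)\le2P(R_\ell>x).\tag{A.11}
$$
By Lemma A.3,
$$
P(D_0>(1+3\varepsilon)x)\le CP(S^*_\ell>x)+n^{-A},
$$
and for $i\ge1$
$$
P(D_i>(1+3\varepsilon)x)\le CP(R_\ell>x)+n^{-A}.
$$
There are $O(n/\ell)$ blocks. Lemma A.7 therefore gives $P(\Delta_n>(1+8\varepsilon)x)\le Cq_n+O(n^{1-A})$. Since $\varepsilon$ and $A$ are arbitrary, (i) follows.

We record a variant for later use. By (A.4), any given $D_i$ exceeds $\varepsilon x$ with probability at most $n^{-c_1\varepsilon/2}$. Hence, under (A.1), there is $\beta'>0$ such that the same coupling satisfies, for every $k\le n$,
$$
P\big(\Delta_n>(1+8\varepsilon)x\ \text{ or }\ \|S_k-W(k)\|>6\varepsilon x\big)\le C\frac n\ell P(R_\ell>x)+n^{-\beta'}.\tag{A.12}
$$

(ii) Consider the $\lfloor n/\ell\rfloor$ disjoint windows of length $\ell$. If $\delta$ is small, then with probability at least $1-n^{-A}$ the process $W$ stays within $\varepsilon x$ of its initial value in each window. On this event, under any coupling, $S^*_\ell$ and the radius of the walk in each window are at most $\Delta_n+\varepsilon x$. The radii are independent copies of $R_\ell$, which gives the first inequality. The second follows from $1-e^{-u}\ge\min(1,u)/2$. ∎

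## Appendix B. Proofs of the results of Section 3

**Proof of Theorem 3.1.** *The lower bound.* Let $0<c<\kappa$, $\delta>0$ and $1<\lambda<3/2$. For large $j$, the numbers $\ell_n=\ell_n(\delta)$ vary by at most a factor 2 on $I_j=(\lambda^j,\lambda^{j+1}]$, and they are $o(\lambda^j)$. Let $n_j^*$ maximize $P(R_{\ell_n}>ca_n)$ over $I_j$, and fill $I_j$ with disjoint windows of length $\ell_{n_j^*}$.

Since $\mathcal I(c,\delta)=\infty$, the probabilities that the walk has radius greater than $ca_{n_j^*}$ in these windows have an infinite sum. The events are independent, so infinitely many of them occur.

If such a window starts at $m$, its length is at most $\ell_m(3\delta)$, and $a_{n_j^*}\ge\lambda^{-\gamma}a_m$. Letting $c\uparrow\kappa$ and $\lambda\downarrow1$, we conclude that for every $\delta>0$
$$
\Gamma(\delta):=\limsup_{m\to\infty}\operatorname{rad}\{S_m,\dots,S_{m+\ell_m(\delta)}\}/a_m\ge\kappa\quad a.s.
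$$

By the Borel–Cantelli lemma, the oscillation of $W$ over $[m,m+\ell_m(\delta)]$ is eventually at most $C\sqrt\delta\,a_m$. Moreover, $a_{m+\ell_m(\delta)}/a_m\to1$. Hence every coupling satisfies
$$
\kappa\le\Gamma(\delta)\le\limsup_{n\to\infty}\|S_n-W(n)\|/a_n+C\sqrt\delta\quad a.s.
$$
This proves (3.1). It also proves (3.2) once an optimal coupling has been constructed. We may now assume that $\kappa<\infty$.

*An almost optimal coupling.* Let $c>\kappa$, choose $\delta$ with $\mathcal I(c,\delta)<\infty$, and write $\ell_n=\ell_n(\delta)$. By (A.11), $\sum_nP(\|X\|>2ca_n)<\infty$. Since $a_m^2/m$ is nonincreasing,
$$
\frac n{a_n^2}E[\|X\|^2;\|X\|>2ca_n]\le4c^2\sum_{m\ge n}(m+1)P(2ca_m<\|X\|\le2ca_{m+1})\to0.\tag{B.1}
$$

Fix $0<\varepsilon<1$. Put $x_j=(1+\varepsilon)^j$ and $m_j=\max\{n:a_n\le x_j\}$. Assumption 3.1 gives $a_{m_j}\sim x_j$ and $m_j>(1+\varepsilon)m_{j-1}$ for large $j$.

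The ranges $(m_j/(1+\varepsilon),m_j]$ are thus disjoint, and $\ell_n\asymp x_j^2/\log m_j$ on the $j$th range. Choose $n$ in that range so as to minimize $P(R_{\ell_n}>ca_n)$, and call the corresponding window length $\ell^{(j)}$. Then
$$
\sum_j\frac{m_j}{\ell^{(j)}}P(R_{\ell^{(j)}}>cx_j)<\infty .
$$
Together with (B.1), this verifies Assumptions 2.2 and 2.3 and condition (A.1) for $n=m_j$, $x=cx_j$ and $\ell=\ell^{(j)}$. Here $\gamma$ is replaced by any larger number below $1/2$.

Apply (A.12) with $\varepsilon^2/8$ in place of $\varepsilon$ and with $k=m_j-m_{j-1}$. Use the first $k$ steps of this coupling on $(m_{j-1},m_j]$, independently for different $j$. Couple the finitely many initial steps arbitrarily.

The failure probabilities are summable. So for all large $j$, the error created in the $j$th stretch is at most $(1+\varepsilon^2)cx_j$ throughout the stretch, and at most $\varepsilon^2cx_j$ at its end. The errors inherited from earlier stretches add up to at most $\varepsilon cx_j+O(1)$. Writing $E(n)=\|S_n-W(n)\|$, we obtain, almost surely,
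$$
\limsup_{n\to\infty}\frac{E(n)}{a_n}\le(1+\varepsilon)(1+2\varepsilon)c,\qquad
\limsup_{j\to\infty}\frac{E(m_j)}{a_{m_j}}\le2\varepsilon c.\tag{B.2}
$$

*An optimal coupling.* By (B.2), for each $i$ there is a coupling whose error $E_i$ satisfies $\limsup E_i(n)/a_n<\kappa+1/i$ a.s., and whose limit superior along some deterministic sequence of times is less than $1/i$. Choose constants $b_i$ such that
$$
P\big(E_i(n)\le b_i+(\kappa+1/i)a_n\text{ for all }n\big)\ge1-2^{-i}.
$$
Then choose $k_i$ from the $i$th deterministic sequence so large that
$$
P(E_i(k_i)>a_{k_i}/i)\le2^{-i},\qquad a_{k_i}\ge ib_{i+1},\qquad a_{k_i}\ge2a_{k_{i-1}}.
$$

Run these couplings independently and in succession, the $i$th one for $k_i$ steps. A time $n$ in the $i$th stretch satisfies $n\ge k_{i-1}$. By the Borel–Cantelli lemma, for large $i$ the error at time $n$ is at most
$$
O(1)+\sum_{h<i}\frac{a_{k_h}}h+b_i+\Big(\kappa+\frac1i\Big)a_n=(\kappa+o(1))a_n .
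$$
Equality therefore holds in (3.1). ∎

**Proof of Corollary 3.1.** By Theorem 3.1, the two rates are attainable exactly when $\kappa<\infty$ and $\kappa=0$, respectively. Since $\mathcal I(c,\delta)$ is nonincreasing in $c$, these are the stated conditions. ∎

## References

Ambrosio, L., Gigli, N. and Savaré, G. (2008). *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed. Birkhäuser.

Bártfai, P. (1966). Die Bestimmung der zu einem wiederkehrenden Prozess gehörenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation. *Studia Sci. Math. Hungar.* 1, 161–168.

Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. *Probab. Theory Related Fields* 178, 827–860.

Breiman, L. (1967). On the tail behavior of sums of independent random variables. *Z. Wahrsch. Verw. Gebiete* 9, 20–25.

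Csörgő, M. and Révész, P. (1981). *Strong Approximations in Probability and Statistics*. Academic Press.

Einmahl, U. (1989). Extensions of results of Komlós, Major, and Tusnády to the multivariate case. *J. Multivariate Anal.* 28, 20–68.

Erdős, P. and Rényi, A. (1970). On a new law of large numbers. *J. Analyse Math.* 23, 103–111.

Götze, F. and Zaitsev, A. Yu. (2001). Multidimensional Hungarian construction for vectors with almost Gaussian smooth distributions. In *Asymptotic Methods in Probability and Statistics with Applications*, 101–132. Birkhäuser.

Komlós, J., Major, P. and Tusnády, G. (1975, 1976). An approximation of partial sums of independent RV's, and the sample DF. I, II. *Z. Wahrsch. Verw. Gebiete* 32, 111–131; 34, 33–58.

Major, P. (1976). The approximation of partial sums of independent RV's. *Z. Wahrsch. Verw. Gebiete* 35, 213–220.

Otto, F. and Villani, C. (2000). Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *J. Funct. Anal.* 173, 361–400.

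Rosenblatt, M. (1952). Remarks on a multivariate transformation. *Ann. Math. Statist.* 23, 470–472.

Sakhanenko, A. I. (1984). Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed (in Russian). *Trudy Inst. Mat.* 3, 4–49.

Sakhanenko, A. I. (2006). Estimates in the invariance principle in terms of truncated power moments (in Russian). *Sibirsk. Mat. Zh.* 47, 1355–1371.

Shao, Q.-M. (1995). Strong approximation theorems for independent random variables and their applications. *J. Multivariate Anal.* 52, 107–130.

Waudby-Smith, I., Larsson, M. and Ramdas, A. (2025). Nonasymptotic and distribution-uniform Komlós–Major–Tusnády approximation. arXiv:2502.06188.

Ye, H. and Austern, M. (2025). Computable bounds for strong approximations with applications. arXiv:2508.03833.

Zaitsev, A. Yu. (1998). Multidimensional version of the results of Komlós, Major and Tusnády for vectors with finite exponential moments. *ESAIM Probab. Statist.* 2, 41–108.

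Zaitsev, A. Yu. (2002). Estimates for the strong approximation in multidimensional central limit theorem. In *Proceedings of the International Congress of Mathematicians*, Vol. III, 107–116. arXiv:math/0304373.
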